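# Kodaira fibrations of slope 11/4 and of signature 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct double Kodaira fibrations of Chern slope 11/4. The largest slope previously known for a Kodaira fibration was 8/3. Our smallest example fibres in two ways over a curve of genus 2, with fibres of genus 9, and has c₁² = 88 and c₂ = 32. Its branch curve is a smooth Hecke correspondence between two Shimura curves attached to ℚ(√7). We also construct, for every curve B of genus 2, a double Kodaira fibration over B × B of signature 4, the smallest possible value.

## 1. Introduction

A *Kodaira fibration* is a non-isotrivial holomorphic submersion, with connected fibres, from a compact complex surface S onto a curve. A *double Kodaira fibration* is a surjective holomorphic map S → B₁ × B₂ whose two components are Kodaira fibrations. It is *double étale* if its branch curve is smooth and étale over both factors. The slope and the signature of S are

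$$\nu(S)=\frac{c_1^2(S)}{c_2(S)},\qquad \sigma(S)=\frac{c_1^2(S)-2c_2(S)}{3}.$$

For a Kodaira fibration, 2 < ν < 3 by the inequalities of Arakelov and Liu [Liu], and σ is a positive multiple of 4 [Me].

### Previously known results

**Slope.** Using finite Heisenberg covers of a product of curves, Causin and Polizzi [CP, Theorem A] constructed double Kodaira fibrations with explicit genera and slope up to 2 + 12/35. The largest known slope is 8/3, obtained by Catanese and Rollenske in 2006 [CR]. They observed that a denser packing of disjoint graphs in a product of curves would give slope 11/4, and asked for such packings. The recent preprint [X] shows that ν < 3 − ε for an absolute constant ε > 0, and it still quotes [CR] as the record.

**Signature.** The smallest known signature is 16 [BD, LLR, PS]. Whether some Kodaira fibration has σ ≤ 12 is stated as an open problem in [LLR], [CP] and [PS].

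**Two bases of genus 2.** Causin and Polizzi found a double Kodaira fibration with both base genera 2, signature 144 and fibre genus 325 [CP, Theorem D]. They asked for the minimal signature and the minimal fibre genus of such a fibration. Polizzi and Sabatino [PS] lowered the two numbers to 16 and 41.

### New results

**Theorem A.** *There are curves B₁, B₂ of genus 2 with the following property. For every k ≥ 1 there is a double étale Kodaira fibration S_k → B₁ × B₂ of degree 4k such that both fibre genera equal 8k + 1 and*

$$c_1^2(S_k)=88k,\qquad c_2(S_k)=32k,\qquad \sigma(S_k)=8k,\qquad \nu(S_k)=\frac{11}{4}.$$

**Corollary B.** *Every rational number in (2, 11/4] is the slope of a Kodaira fibration of fibre genus 9.*

**Theorem C.** *For every curve B of genus 2 and every k ≥ 1 there is a double étale Kodaira fibration S → B × B of signature 4k, with both fibre genera equal to 10k + 1. Hence the signatures of Kodaira fibrations are exactly the positive multiples of 4.*

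| | [CP] | Best previous | This paper |
|---|---|---|---|
| Largest slope | 2 + 12/35 | 8/3 | **11/4** |
| Smallest signature | 128 | 16 | **4** (optimal) |
| Smallest signature, both bases of genus 2 | 144 | 16 | **4** (optimal) |
| Smallest fibre genus, both bases of genus 2 | 325 | 41 | **9** |

We do not assert that B₁ ≅ B₂ in Theorem A. If the two bases are required to be isomorphic, Theorem C gives fibre genus 11. We determine neither the minimal fibre genus nor the supremum of the slopes.

The main new ingredient is the following curve.

**Theorem D.** *There are curves B₁, B₂ of genus 2 and a smooth connected curve D ⊂ B₁ × B₂ that is étale of degree 4 over each factor.*

The principle that a smooth étale correspondence of large degree gives a large slope is due to Catanese and Rollenske [CR], who reached degree 3 in genus 2 with graphs of automorphisms. We use a Hecke correspondence instead.

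The idea of writing the class of the branch curve as a sum of cup products comes from [CP]. We apply it without requiring the resulting cover to be Galois, and this keeps the invariants small.

## 2. From a correspondence to a fibration

**Proposition 2.1.** *Let B₁, B₂ be curves of genus 2, let X = B₁ × B₂, and let D ⊂ X be a smooth curve, étale of degree m ≥ 1 over each factor. Suppose that*

$$[D]=x_1y_1+\dots+x_sy_s\quad\text{in } H^2(X,\mathbb F_2),$$

*where s ≥ 1 and x_j, y_j ∈ H¹(X, 𝔽₂). Suppose also that x₁, …, x_s restrict to linearly independent classes on each of the two factors.*

*Let k ≥ 1 and N = 2ˢk. Then there is a double étale Kodaira fibration f: S → X of degree 2N, with branch curve D, such that both fibre genera equal 1 + N(4 + m)/2 and*

$$c_1^2(S)=N(16+7m),\qquad c_2(S)=N(8+2m),\qquad \sigma(S)=Nm.$$

*Proof.* **An étale cover.** The map GL₄(ℤ) → GL₄(𝔽₂) is onto. So the restrictions of x₁, …, x_s to B_i lift to part of a basis of H¹(B_i, ℤ), and these lifts define a surjection π₁(B_i) → ℤˢ. Add the two surjections and reduce, to obtain

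$$\varphi:\pi_1(X)=\pi_1(B_1)\times\pi_1(B_2)\longrightarrow \mathbb Z/2k\times(\mathbb Z/2)^{s-1}.$$

Let Y → X be the corresponding étale cover of degree N, and let E ⊂ Y be the preimage of D. Since φ is surjective on each factor, both maps Y → B_i have connected fibres. These fibres have Euler characteristic −2N, and each meets E transversally in Nm points.

**A double cover.** Each x_j factors through φ, so it pulls back to zero on Y. Therefore [E] = 0 in H²(Y, 𝔽₂), and [E] = 2ℓ for some ℓ ∈ H²(Y, ℤ). The class ℓ has type (1,1), so it is the first Chern class of a line bundle. Since Pic⁰(Y) is divisible, 𝒪_Y(E) has a square root.

Let S → Y be the associated double cover branched along E, and let f: S → X be the composite map.

Near a point of E, choose local coordinates z₁, z₂ pulled back from B₁, B₂. Then E is given by z₂ = h(z₁), with dh nowhere zero, and S is given by w² = z₂ − h(z₁). Both (z₁, w) and (z₂, w) are local coordinates on S. Thus S is smooth and both maps S → B_i are submersions.

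**Invariants.** A fibre of S → B_i is a double cover of a fibre of Y → B_i, branched at Nm > 0 points. It is therefore connected, and its genus g satisfies

$$2g-2=4N+Nm.$$

Hence c₂(S) = 2(2g − 2) = N(8 + 2m).

We have K_X² = 8, K_X·D = 4m and deg K_D = 2m. Adjunction gives

$$D^2=-2m. \tag{2.1}$$

Numerically K_S = f\*(K_X + D/2), so

$$c_1^2(S)=2N\left(8+4m-\frac m2\right)=N(16+7m),\qquad \sigma(S)=Nm.$$

Finally, suppose that one of the fibrations were isotrivial. By the Fischer–Grauert theorem it would be a holomorphic bundle, and its structure group would be finite. A finite étale cover of S would then be a product of curves, forcing σ(S) = 0. This contradicts σ(S) = Nm. ∎

The slope in Proposition 2.1 is (16 + 7m)/(8 + 2m), which equals 11/4 when m = 4.

## 3. A smooth Hecke correspondence

### 3.1. The quaternion algebra

Let F = ℚ(√7) ⊂ ℝ, with ring of integers R = ℤ[√7] and discriminant 28. Write t ↦ t′ for Galois conjugation. Let 𝔩 be the unique prime above 2; it has norm 2. The prime 3 splits:

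$$3R=\mathfrak p\mathfrak q,\qquad \mathfrak p=(\sqrt7+2),\qquad \mathfrak q=(\sqrt7-2).$$

The completions of R at 𝔭 and at 𝔮 are both ℤ₃.

Let A be the quaternion algebra over F ramified exactly at 𝔩 and at the real place t ↦ t′. Write trd and nrd for its reduced trace and reduced norm. The other real place gives an embedding A ⊂ M₂(ℝ). Through it, elements of positive reduced norm act holomorphically on the upper half-plane ℍ. For an order 𝒪 ⊂ A, let 𝒪¹ be its group of elements of reduced norm 1.

We use two standard facts about a maximal order 𝒪 ⊂ A.

**(F1) Area.** The group 𝒪¹/±1 is a cocompact Fuchsian group of coarea

$$\frac{8\pi\,28^{3/2}\,\zeta_F(2)}{(4\pi^2)^2}\,(N\mathfrak l-1)=2\pi\,\zeta_F(-1)=\frac{4\pi}{3}.$$

The first expression is Shimizu's volume formula; see [MR, §11.1] or [V, Ch. 39]. The first equality is the functional equation. The second follows from Siegel's formula [Z], in which σ₁ is the sum of divisors:

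$$\zeta_F(-1)=\frac1{60}\sum_{\substack{b\text{ even}\\ b^2<28}}\sigma_1\!\left(\frac{28-b^2}{4}\right)=\frac{8+2\cdot12+2\cdot4}{60}=\frac23 .$$

**(F2) Approximation.** Let η ∈ R^× be totally positive. Then every element of

$$\mathcal O/3\mathcal O=\mathcal O/\mathfrak p\mathcal O\times\mathcal O/\mathfrak q\mathcal O\cong M_2(\mathbb F_3)\times M_2(\mathbb F_3)$$

whose determinant is η mod 3 lifts to an element of 𝒪^× of reduced norm η. This follows from the Hasse–Schilling norm theorem and Eichler's strong approximation theorem [V, Chs. 14 and 28]. Strong approximation applies because A splits at a real place.

### 3.2. The groups

Fix a maximal order 𝒪₁, and identify its completions at 𝔭 and at 𝔮 with M₂(ℤ₃). At 𝔭 consider the lattices

$$L_1=\mathbb Z_3\oplus\mathbb Z_3,\qquad L_2=\mathbb Z_3\oplus3\mathbb Z_3 .$$

Let 𝒪₂ be the maximal order that agrees with 𝒪₁ away from 𝔭 and has completion End(L₂) at 𝔭. Put 𝒪₀ = 𝒪₁ ∩ 𝒪₂. The three orders have the same completion M₂(ℤ₃) at 𝔮. Let ρ denote reduction of that completion modulo 3.

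Let Q ⊂ SL₂(𝔽₃) be the quaternion subgroup. It has index 3 and consists of ±I together with the six elements of trace 0. It is normal in GL₂(𝔽₃), with quotient the symmetric group 𝔖₃. Define

$$\Gamma_i=\{\gamma\in\mathcal O_i^1:\rho(\gamma)\in Q\},\qquad i=0,1,2.$$

Each Γ_i contains −1, and Γ₀ = Γ₁ ∩ Γ₂.

**Lemma 3.1.** *Let γ₁ ∈ Γ₁ and γ₂ ∈ Γ₂. If γ = γ₂⁻¹γ₁ fixes a point of ℍ, then γ = ±1.*

*Proof.* Suppose that γ ≠ ±1, and put t = trd γ. The element γ is elliptic, so |t| < 2. At the ramified real place γ is a unit quaternion, so |t′| ≤ 2.

**Step 1: t ∈ 𝔭⁻¹.** The element γ is integral at every prime other than 𝔭. At 𝔭, the inclusions 3L₁ ⊂ L₂ ⊂ L₁ give 3·End(L₂) ⊂ End(L₁). Hence 3γ ∈ End(L₁), so 3t is integral at 𝔭. Thus t ∈ 𝔭⁻¹.

**Step 2: the possible traces.** Put

$$u=\frac{1+\sqrt7}{3}=1.215\ldots,\qquad u'=-0.548\ldots$$

Since u − 1 = 1/(√7 + 2), we have ℤ + ℤu ⊂ 𝔭⁻¹. Both groups contain R = ℤ + 3ℤu with index 3, so 𝔭⁻¹ = ℤ + ℤu.

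Write t = a + bu with a, b ∈ ℤ. Replacing γ₁ by −γ₁ if necessary, assume b ≥ 0. Since b(u − u′) = t − t′ < 4 and u − u′ > 1.76, we have b ≤ 2.

- If b = 2, then t < 2 forces a ≤ −1. But then t′ ≤ −1 + 2u′ < −2, which is impossible.
- If b = 1, then t < 2 and t′ ≥ −2 force a ∈ {0, −1}.
- If b = 0, then a ∈ {0, 1, −1}.

Therefore

$$t\in\{0,\ 1,\ -1,\ u,\ u-1\}.$$

**Step 3: the prime 𝔩 excludes t = 0.** If t = 0, then γ² = −1. Since −7 ≡ 1 mod 8, the number −7 is a square in ℚ₂. So F_𝔩 = ℚ₂(√7) contains a square root ι of −1. In the division algebra A ⊗ F_𝔩 we get (γ − ι)(γ + ι) = 0. Hence γ = ±ι and t = ±2ι ≠ 0, a contradiction.

**Step 4: the prime 𝔮 excludes the other values.** We compute in R_𝔮 = ℤ₃, which contains u. The equation 3u² − 2u − 2 = 0 gives u ≡ −1 mod 3. Then 3u² ≡ 3 mod 9, so 2u ≡ 1 and u ≡ 5 mod 9. The four remaining values of t are therefore congruent to

$$1,\ 8,\ 5,\ 4\pmod 9. \tag{3.1}$$

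In particular ρ(γ) has nonzero trace. Since ρ(γ) ∈ Q, it follows that ρ(γ) = ±I. Write γ = ±(I + 3M) with M ∈ M₂(ℤ₃). From

$$1=\det\gamma=1+3\operatorname{tr}M+9\det M$$

we get tr M ≡ 0 mod 3. Thus t = ±(2 + 3 tr M) ≡ ±2 mod 9, contradicting (3.1). ∎

### 3.3. Proof of Theorem D

Taking γ₁ = 1 or γ₂ = 1 in Lemma 3.1 shows that Γ₁/±1 and Γ₂/±1 act freely on ℍ. Put

$$B_1=\Gamma_1\backslash\mathbb H,\qquad B_2=\Gamma_2\backslash\mathbb H,\qquad D=\Gamma_0\backslash\mathbb H .$$

For i = 1, 2, fact (F2) with η = 1 shows that reduction at 𝔭 and 𝔮 gives a surjection

$$\mathcal O_i^1\longrightarrow \mathrm{SL}(L_i/3L_i)\times \mathrm{SL}_2(\mathbb F_3).$$

Hence Γ_i has index 3 in 𝒪_i¹. By (F1), B_i is a compact hyperbolic surface of area 4π, so it has genus 2.

The same surjection shows that Γ_i acts transitively on the four lines of L_i/3L_i. The subgroup Γ₀ is the stabiliser in Γ₁ of the line L₂/3L₁. It is also the stabiliser in Γ₂ of the line 3L₁/3L₂. So both natural maps p_i: D → B_i are étale of degree 4.

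The map (p₁, p₂): D → B₁ × B₂ is therefore an immersion, and it remains to prove that it is injective. Suppose that z, w ∈ ℍ have the same image in B₁ × B₂. Then w = γ₁z = γ₂z with γ_i ∈ Γ_i, so γ₂⁻¹γ₁ fixes z. By Lemma 3.1, γ₁ = ±γ₂, and this element lies in Γ₁ ∩ Γ₂ = Γ₀. So z and w define the same point of D.

Since D is compact, (p₁, p₂) is a closed embedding. ∎

## 4. The class of the correspondence modulo 2

Keep the notation of §3 and put X = B₁ × B₂. Let ⟨ , ⟩ denote the unimodular cup-product pairing on H¹(B_i, ℤ). Define

$$T=p_{2*}p_1^*:H^1(B_1,\mathbb Z)\to H^1(B_2,\mathbb Z),\qquad T^\dagger=p_{1*}p_2^* .$$

Then

$$\langle Ta,b\rangle=\int_Dp_1^*a\cup p_2^*b=\langle a,T^\dagger b\rangle . \tag{4.1}$$

**Lemma 4.1.** *We have T†T = 10·id and TT† = 10·id.*

*Proof.* The unit ε = 8 + 3√7 is totally positive and congruent to −1 modulo 3. Apply (F2) to 𝒪₁, prescribing at 𝔭 a matrix that preserves the line L₂/3L₁. We obtain elements

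- r ∈ 𝒪₀¹ with ρ(r) ∉ Q, and
- w ∈ 𝒪₀^× with nrd w = ε, so that det ρ(w) = −1.

Both elements normalise Γ₀, Γ₁ and Γ₂. They induce automorphisms of D, B₁ and B₂, for which p₁ and p₂ are equivariant. Thus T†T commutes with r\* and w\*.

In GL₂(𝔽₃)/Q ≅ 𝔖₃, the image of r is a 3-cycle and the image of w is a transposition. Hence, as automorphisms of B₁, the element r has order 3 and wrw⁻¹ = r⁻¹.

The automorphism r acts nontrivially on the two-dimensional space H^{1,0}(B₁). Otherwise B₁/⟨r⟩ would have genus 2, contradicting the Hurwitz formula. Moreover, w\* interchanges the eigenspaces of r\* for the two primitive cube roots of unity. So these eigenspaces are both lines, and H^{1,0}(B₁) is irreducible under ⟨r, w⟩.

The real operator T†T preserves the Hodge decomposition. By Schur's lemma it acts by a scalar c on H^{1,0}, and hence by c̄ on H^{0,1}. For 0 ≠ α ∈ H^{1,0}, equation (4.1) gives

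$$c\,\langle\alpha,\bar\alpha\rangle=\langle T\alpha,T\bar\alpha\rangle=\bar c\,\langle\alpha,\bar\alpha\rangle .$$

So c is real, and T†T = c·id on the rank 4 group H¹(B₁, ℤ).

By the Künneth decomposition, a correspondence of bidegree (d₁, d₂) has self-intersection 2d₁d₂ − tr(T†T). By (2.1), D² = −8. Therefore

$$-8=32-4c,$$

and c = 10. Then T† = 10T⁻¹ over ℚ, which also gives TT† = 10·id. ∎

**Lemma 4.2.** *In H²(X, 𝔽₂) we have [D] = xy, where x, y ∈ H¹(X, 𝔽₂) and x restricts to a nonzero class on each factor.*

*Proof.* By Lemma 4.1, both T and T† multiply the cup-product pairing by 10. The pairings are unimodular of rank 4, so |det T| = 100. The cokernel of T is killed by 10, so its 2-primary part is (ℤ/2)². Hence T mod 2 has rank 2, and so does its adjoint T† mod 2. Since 10 is even, the images of both maps are isotropic modulo 2.

Now work with coefficients in 𝔽₂. The Künneth components of [D] in H² ⊗ H⁰ and H⁰ ⊗ H² vanish, because D has bidegree (4, 4). By (4.1), the component in H¹ ⊗ H¹ is the tensor corresponding to T under Poincaré duality. Thus

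$$[D]=a_1\otimes b_1+a_2\otimes b_2,$$

where a₁, a₂ is a basis of im T† and b₁, b₂ is a basis of im T.

Regard these four classes as classes on X. By isotropy, a₁a₂ = 0 and b₁b₂ = 0. Hence

$$(a_1+b_2)(a_2+b_1)=a_1b_1+a_2b_2=[D].$$

Take x = a₁ + b₂ and y = a₂ + b₁. ∎

## 5. Slope 11/4

**Proof of Theorem A.** By Theorem D and Lemma 4.2, Proposition 2.1 applies with m = 4, s = 1 and N = 2k. It gives a double étale Kodaira fibration of degree 4k, with fibre genera 8k + 1 and with c₁² = 88k, c₂ = 32k and σ = 8k. ∎

**Proof of Corollary B.** Write the given rational number as 2 + 3n/(4h), with integers 1 ≤ n ≤ h. Take a connected étale cover of B₁ of degree n. Then take a connected double cover of that curve, branched at 4(h − n) points. The resulting curve C has degree 2n over B₁ and satisfies 2g(C) − 2 = 4h.

Let Z → C be the pullback of the genus 9 fibration S₁ → B₁. It is again a Kodaira fibration, and c₂(Z) = 16·4h = 64h.

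For a smooth fibration, 3σ is the self-intersection of the relative canonical class, and that class is compatible with base change. So σ(Z) = 2n·8 = 16n, and

$$\nu(Z)=2+\frac{3\sigma(Z)}{c_2(Z)}=2+\frac{3n}{4h}.\qquad∎$$

Following [CR], call a double étale Kodaira fibration *standard* if there are étale Galois covers B → B₁ and B → B₂ such that the preimage of the branch curve in B × B is a disjoint union of graphs of automorphisms. Catanese and Rollenske record Kollár's remark that this need not be possible, but neither they nor Causin and Polizzi knew a concrete example.

**Proposition 5.1.** *The fibrations of Theorem A are not standard.*

*Proof.* Suppose that such covers exist. They correspond to finite-index normal subgroups N_i ⊂ Γ_i containing −1. By Lemma 3.1, the curve (N₁ ∩ N₂)\ℍ embeds in N₁\ℍ × N₂\ℍ as a component of the preimage of D. It must have degree 1 over both factors. So N₁ = N₂, and this group N is normalised by both Γ₁ and Γ₂.

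Consider the Bruhat–Tits tree of SL₂(F_𝔭), and its edge joining [L₁] and [L₂]. By §3.3, Γ_i is transitive on the four edges at [L_i]. Since the tree is connected, ⟨Γ₁, Γ₂⟩ is transitive on all edges. Its normal subgroup N fixes one edge pointwise, so it fixes the whole tree. Hence N = {±1}, which does not have finite index in Γ₁. ∎

## 6. Signature 4

**Proof of Theorem C.** Let B be any curve of genus 2. Choose a symplectic basis α₁, β₁, α₂, β₂ of H¹(B, 𝔽₂), and let μ generate H²(B, 𝔽₂). On B × B, use unprimed symbols for pullbacks from the first factor and primed symbols for pullbacks from the second. The class of the diagonal is

$$[\Delta]=\mu+\mu'+\sum_{j=1}^2(\alpha_j\beta_j'+\beta_j\alpha_j').$$

Put

$$x_1=\beta_1+\alpha_2',\qquad y_1=\alpha_1+\beta_2+\alpha_1',$$

$$x_2=\alpha_1+\beta_2',\qquad y_2=\alpha_2+\beta_1'+\alpha_2'.$$

Expanding the products gives

$$x_1y_1=\mu+\beta_1\alpha_1'+\beta_2\alpha_2'+\alpha_1\alpha_2',$$

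$$x_2y_2=\mu'+\alpha_1\beta_1'+\alpha_2\beta_2'+\alpha_1\alpha_2'.$$

Hence [Δ] = x₁y₁ + x₂y₂. The classes x₁, x₂ restrict to β₁, α₁ on the first factor and to α₂, β₂ on the second. Both pairs are linearly independent.

Proposition 2.1 therefore applies with m = 1, s = 2 and N = 4k. It gives fibre genera 10k + 1 and

$$c_1^2=92k,\qquad c_2=40k,\qquad \sigma=4k.$$

The last assertion of the theorem follows because the signature of every Kodaira fibration is a positive multiple of 4. ∎

**Remark.** The bound σ ≥ 16 proved in [PS] concerns *Galois* covers branched over the diagonal, so it does not conflict with Theorem C. The identity for [Δ] above is the cohomological counterpart of the Heisenberg quotient of order 32 found in [PS]. A surface of signature 4 can also be obtained from their cover. Its only nontrivial inertia group is the centre, so a subgroup of order 4 that meets the centre trivially acts freely, and the quotient has signature 16/4 = 4.

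## References

[BD] J. Bryan, R. Donagi, *Surface bundles over surfaces of small genus*, Geom. Topol. 6 (2002), 59–67.

[CP] A. Causin, F. Polizzi, *Surface braid groups, finite Heisenberg covers and double Kodaira fibrations*, arXiv:1905.03170.

[CR] F. Catanese, S. Rollenske, *Double Kodaira fibrations*, J. Reine Angew. Math. 628 (2009), 205–233; arXiv:math/0611428.

[Liu] K. Liu, *Geometric height inequalities*, Math. Res. Lett. 3 (1996), 693–702.

[LLR] J. A Lee, M. Lönne, S. Rollenske, *Double Kodaira fibrations with small signature*, arXiv:1711.01792.

[Me] W. Meyer, *Die Signatur von Flächenbündeln*, Math. Ann. 201 (1973), 239–264.

[MR] C. Maclachlan, A. W. Reid, *The Arithmetic of Hyperbolic 3-Manifolds*, Graduate Texts in Mathematics 219, Springer, 2003.

[PS] F. Polizzi, P. Sabatino, *Extra-special quotients of surface braid groups and double Kodaira fibrations with small signature*, arXiv:2102.04963.

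[V] J. Voight, *Quaternion Algebras*, Graduate Texts in Mathematics 288, Springer, 2021.

[X] *Chern slope of Kodaira fibrations*, preprint, arXiv:2612.14898 (2026).

[Z] D. Zagier, *On the values at negative integers of the zeta-function of a real quadratic field*, Enseign. Math. 22 (1976), 55–95.
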